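# Sharp strong approximation under sub-linear expectations, and a Komlós–Major–Tusnády theorem for martingales

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S_n$ be a sum of centred i.i.d. variables under a sub-linear expectation, with positive lower variance and a finite moment of order $p>2$. We construct a $G$-Brownian motion $B$ such that $S_n-B_n=O(n^{\max(1/p,\,1/10)}\log^2 n)$ quasi-surely. Both exponents are sharp. In particular, the Komlós–Major–Tusnády theorem fails under variance uncertainty, even for bounded variables. The sharp Prokhorov rate in the invariance principle for bounded variables is $n^{-1/3}$, up to logarithms. Without variance uncertainty the classical rates return, up to logarithms. This follows from a new theorem in classical probability: every real martingale with bounded increments and predictable variation $V_n\to\infty$ satisfies $S_n=W(V_n)+O(\log^4V_n)$ almost surely, for some Brownian motion $W$.

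## 1. Introduction

Zhang [21] found necessary and sufficient conditions for the law of the iterated logarithm (LIL) under a sub-linear expectation. Classically, the LIL and its refinements are explained by strong approximation: the walk stays close to a Brownian path. We determine how close it can stay under a sub-linear expectation.

### Setting

Let $(X_k)$ be i.i.d. under $\hat{\mathbb E}$ in the sense of Peng [15], and let $S_n=X_1+\dots+X_n$. For some $p>2$, assume
$$
\hat{\mathbb E}X_1=\hat{\mathbb E}[-X_1]=0,\qquad \hat{\mathbb E}|X_1|^p<\infty,\qquad 0<\underline\sigma^2:=-\hat{\mathbb E}[-X_1^2]\le\overline\sigma^2:=\hat{\mathbb E}X_1^2. \tag{1}
$$

We use the standard representations [6, 8, 11, 15].

* $\Theta$ is the set of laws $\mu$ with $\int\varphi\,d\mu\le\hat{\mathbb E}\varphi(X_1)$ for all bounded Lipschitz $\varphi$. It is convex and weakly compact. Its members are centred and have uniformly bounded $p$-th moments. Their variances fill $[\underline\sigma^2,\overline\sigma^2]$.
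* $\mathcal P$ is the set of laws on $\mathbb R^{\mathbb N}$ under which the conditional law of each $X_k$, given its past, lies in $\Theta$. It represents $\hat{\mathbb E}$ on bounded Lipschitz cylinder functions, and it is the family $\widetilde{\mathscr P}$ of [21].
* $\mathcal Q$ is the set of laws of continuous martingales $B$ with $B_0=0$ and $\underline\sigma^2dt\le d\langle B\rangle_t\le\overline\sigma^2dt$. It is convex and weakly compact. Under $\hat{\mathbb E}_G=\sup_{Q\in\mathcal Q}E_Q$, the process $B$ is a $G$-Brownian motion.

Call a rate $a_n$ **attainable** if every $P\in\mathcal P$ can be coupled with some $Q\in\mathcal Q$, and every $Q$ with some $P$, so that $S_n-B_n=O(a_n)$ almost surely.

Under the supremum of these couplings, $(X_k)$ is the given i.i.d. sequence, $B$ is a $G$-Brownian motion, and $S_n-B_n=O(a_n)$ quasi-surely. Consequently, any Borel property of sequences that is unaffected by $O(a_n)$ perturbations has the same upper capacity, and the same lower capacity, for $(S_n)$ as for $(B_n)$.

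For a finite horizon, let $\beta_n(r)$ be the infimum of those $\beta$ for which every $P$ can be coupled with some $Q$, and every $Q$ with some $P$, so that
$$\Pr\Big(\max_{k\le n}|S_k-B_k|>r\Big)\le\beta .$$

### Previous results

For classical i.i.d. variables, Komlós, Major and Tusnády (KMT) and Major [13] obtained the optimal rates: $o(n^{1/p})$ under a $p$-th moment, and $O(\log n)$ under an exponential moment. There are extensions to independent vectors [19], weakly dependent sequences [2] and ergodic Markov chains [14]. For general martingales, Strassen's method [18] gives at best $n^{1/4}$, up to logarithms, and this is a limit of Skorokhod embedding [12]. I know of no better exponent for general martingales, even with bounded increments and constant conditional variance.

Under sub-linear expectations, the following are known.

* Zhang [20] proved Donsker's theorem, and Gu and Zhang [10] proved Strassen's functional LIL. Zhang and Song [22] proved limit forms of the LIL by Skorokhod embedding.
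* For bounded Lipschitz functions of the endpoint, Song [16] obtained the rate $n^{-1/2}\log n$ under (1) with $p=3$.
* For paths, Dolinsky [7], extending work of Sakhanenko, obtained a coupling bound $Cn/r^3$. He deduced the rate $n^{-1/8}$ for bounded Lipschitz functionals. His result also covers vectors and functionals of the quadratic variation.

### New results

The lower bounds use the following condition.

> **(S)** The laws in $\Theta$ are supported in a fixed bounded interval, $\underline\sigma<\overline\sigma$, and some law in $\Theta$ with variance $\overline\sigma^2$ has a nonzero third moment.

For example, (S) holds if $\hat{\mathbb E}\varphi(X_1)=\max\{E\varphi(\xi),E\varphi(2\xi)\}$, where $\xi$ equals $2$ with probability $1/3$ and $-1$ otherwise.

**Theorem 1.** Assume (1).

(a) The rate $n^{\max(1/p,\,1/10)}\log^2n$ is attainable.

(b) If $\underline\sigma=\overline\sigma$, then $n^{1/p}\log^5n$ is attainable. If $X_1$ is also bounded, then $\log^4n$ is attainable.

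(c) Under (S), the rate $n^{1/10}\log^{-C}n$ is not attainable, for some $C$.

The exponent $1/p$ is sharp for the classical reason. If $\mu\in\Theta$ has an infinite moment of order $p'>p$, then $\limsup|X_n|/n^{1/p'}=\infty$ under $\mu^{\otimes\mathbb N}$, whereas $B_n-B_{n-1}=O(\sqrt{\log n})$.

**Theorem 2.** Assume (1), and put $q=\min(p,4)$. There is a constant $C$ such that the following hold for all large $n$.

(a) For $1\le r\le\sqrt n/\log n$,
$$\beta_n(Cr\log n)\le C\big(nr^{-p}+\sqrt n\,r^{3-2q}+n^{-1}\big).$$

(b) Under (S), for $1\le r\le n^{1/6}\log^{-C}n$ there is $P\in\mathcal P$ such that every coupling of $P$ with any $Q\in\mathcal Q$ satisfies
$$\Pr\Big(\max_{k\le n}|S_k-B_k|>r\Big)\ge\min\Big\{\frac15,\ \frac{\sqrt n}{r^5\log^Cn}\Big\}.$$

Thus under (S), in the range of (b), $\beta_n(r)$ equals $\min(1,\sqrt n/r^5)$ up to logarithmic factors.

Define the Prokhorov error by $\Pi_n=\inf\{x>0:\beta_n(x\sqrt n)\le x\}$. Let $S^{(n)}$ be the polygon through the points $(k/n,S_k/\sqrt n)$, and put
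$$e_n=\sup_F\big|\hat{\mathbb E}F(S^{(n)})-\hat{\mathbb E}_GF(B)\big|,$$
where $F:C[0,1]\to[-1,1]$ ranges over the 1-Lipschitz functionals.

**Corollary.** Under (1), for large $n$,
$$\Pi_n+e_n\le Cn^{-\min\{(p-2)/(2p+2),\,1/3\}}\log n .$$
Under (S), also $\Pi_n\ge n^{-1/3}\log^{-C}n$ and $e_n\ge n^{-2/5}\log^{-C}n$.

For one-dimensional path functionals, this improves the exponent $1/8$ whenever $p>3$. It also shows that Song's rate does not extend to paths.

The last theorem concerns ordinary martingales. Its covariance hypothesis is automatic when $d=1$.

**Theorem 3.** Let $(S_k,\mathcal F_k)$ be a martingale in $\mathbb R^d$ with $S_0=0$. Suppose its increments satisfy $|X_k|\le1$ and $E[X_kX_k^{\mathsf T}\mid\mathcal F_{k-1}]=v_kI$, where the $v_k$ are random and $V_k=v_1+\dots+v_k\to\infty$ a.s. On an extension of the probability space, the following hold.

(a) For $T\ge3$ and $\lambda\ge\log T$, there is a standard Brownian motion $W$ with
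$$\Pr\Big(\max_{k:\,V_k\le T}|S_k-W(V_k)|>C_d\lambda^4\Big)\le e^{-\lambda}.$$

(b) There is a standard Brownian motion $W$ with $S_k-W(V_k)=O(\log^4V_k)$ a.s.

The coupling in Theorem 3 anticipates the future, so $W(V_k)$ need not be a martingale. This is why Theorem 3 is compatible with Theorem 1(c).

**Conventions.** Constants $C$ may change from line to line. They depend only on $d$ in Section 2, and only on $\Theta$ and $p$ afterwards. Couplings are glued using fresh independent randomness. Our requirements on couplings are Borel conditions on their laws, so conditional couplings can be selected measurably by the Jankov–von Neumann theorem.

## 2. Proof of Theorem 3

We use induction over dyadic lengths, as in [5, 13]. The new step is to insert the endpoint error of the first half as a drift into the Gaussian second half. The resulting path has a nearly Gaussian law. Its endpoint is closer still to Gaussian, with a bound that does not involve the inserted error. A transport argument then restores the exact Gaussian law while moving the endpoint very little.

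Freedman's inequality [9], applied to each coordinate, gives for $\lambda\ge1$
$$
\Pr\big(\exists k:\ V_k\le m,\ |S_k|>C(\sqrt{m\lambda}+\lambda)\big)\le e^{-\lambda}. \tag{2}
$$
Brownian motion on $[0,m]$ satisfies the same bound.

### Two lemmas

Let $\gamma$ denote standard Gaussian measure, in any dimension. Call a law **$(\varepsilon,\alpha)$-Gaussian** if it is within total variation distance $\alpha$ of a probability measure $f\gamma$ with $|f-1|\le\varepsilon$ everywhere.

We use the following criterion. Suppose $\nu=f\gamma$, that $|f-1|\le\varepsilon\le1/3$ on a set $A$, and that $\nu(A^c),\gamma(A^c)\le\alpha$. Then
$$
\nu\text{ is }(3\varepsilon,2\alpha)\text{-Gaussian}. \tag{3}
$$
To see this, replace $f$ by $1$ on $A^c$ and normalize.

**Lemma 1.** The following hold with absolute constants.

(a) An $(\varepsilon,\alpha)$-Gaussian vector $U$, with $\varepsilon\le1/2$, can be coupled with $U'\sim\gamma$ so that $\Pr(|U-U'|>C\varepsilon)\le\alpha$.

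(b) Suppose $(U,Z)$ is $(\varepsilon,\alpha)$-Gaussian and $U$ is $(\varepsilon',\alpha)$-Gaussian, where $\varepsilon,\varepsilon'\le1/6$. Then there is a coupling with $(U',Z')\sim\gamma$ such that, outside probability $3\alpha$,
$$|U-U'|\le C\varepsilon',\qquad |Z-Z'|\le C\varepsilon .$$

*Proof.* (a) By maximal coupling, we may assume that $U$ has law $\nu=f\gamma$ with $|f-1|\le\varepsilon$. For a closed set $A$ with $0<\gamma(A)<1$,
$$\frac{\nu(A)}{1-\nu(A)}\le e^{3\varepsilon}\frac{\gamma(A)}{1-\gamma(A)}.$$
Let $\Phi$ be the normal distribution function. The derivative of $\log(\Phi/(1-\Phi))$ is bounded below by a positive constant. Hence
$$\nu(A)\le\Phi\big(\Phi^{-1}(\gamma(A))+C\varepsilon\big)\le\gamma\{x:\operatorname{dist}(x,A)\le C\varepsilon\}.$$
The second inequality is Gaussian isoperimetry [4]. By Strassen's theorem [17], this bound for all closed $A$ gives a coupling with $|U-U'|\le C\varepsilon$ a.s.

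(b) Change $(U,Z)$ on an event of probability at most $\alpha$ to obtain $(\tilde U,\tilde Z)$, whose density is within $\varepsilon$ of $1$. Given $\tilde U$, the density of $\tilde Z$ is within $3\varepsilon$ of $1$. Applying (a) conditionally gives $Z'\sim\gamma$, independent of $\tilde U$, with $|\tilde Z-Z'|\le C\varepsilon$.

The vector $\tilde U$ is $(\varepsilon',2\alpha)$-Gaussian. Use (a) to construct $U'$ from $\tilde U$ and fresh randomness. Then $U'$ is independent of $Z'$. ∎

The next lemma is a relative-error form of the Lindeberg argument for martingales; compare [3].

**Lemma 2.** Let $S$ be as in Theorem 3, and let $\tau$ be a finite stopping time with $|V_\tau-m|\le1$. Let $Z\sim\gamma$ be independent of $S_\tau$. If $\lambda\ge\max(1,\log m)$ and $m\ge C_0\lambda^3$, then $(S_\tau+\sqrt mZ)/\sqrt{2m}$ is $(C\lambda^{3/2}m^{-1/2},\,2e^{-\lambda})$-Gaussian.

*Proof.* Let $\phi_t$ be the density of $N(0,tI)$. By (2), we can choose $C'$ so that both $N(0,2mI)$ and the law of $S_\tau+\sqrt mZ$ give mass at most $e^{-\lambda}$ to $\{|y|>C'\sqrt{m\lambda}\}$. Fix $y$ with $|y|\le C'\sqrt{m\lambda}$. By (3), it suffices to prove
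$$
E\phi_m(y-S_\tau)=\phi_{2m}(y)\big(1+O(\lambda^{3/2}m^{-1/2})\big). \tag{4}
$$

Let $\zeta$ be the first $k$ with $|S_k|>C''\sqrt{m\lambda}$. By (2), we can choose $C''$ so that
$$m^{-d/2}\Pr(\zeta\le\tau)\le Ce^{-\lambda}\phi_{2m}(y).$$

Put $h_k=\phi_{2m-V_k}(y-S_k)$ for $k\le\tau\wedge\zeta$. Consider the region $m-1\le t\le2m$, $|z|\le C\sqrt{m\lambda}$. There, a change of at most $1$ in $t$ and in $z$ changes $\phi_t(z)$ by a bounded factor, and
$$|\nabla^3\phi_t|\le C(\lambda/m)^{3/2}\phi_t,\qquad|\partial_t^2\phi_t|\le C(\lambda/m)^2\phi_t .$$
Also $\partial_t\phi=\frac12\Delta\phi$ and $E[|X_{k+1}|^3\mid\mathcal F_k]\le d\,v_{k+1}$. Taylor's formula therefore gives, on $\{k<\tau\wedge\zeta\}$,
$$E[h_{k+1}\mid\mathcal F_k]=(1+\theta_k)h_k,\qquad|\theta_k|\le Cv_{k+1}(\lambda/m)^{3/2}.$$
Thus $\sum_{k<\tau\wedge\zeta}|\theta_k|\le C\lambda^{3/2}m^{-1/2}$, which is small if $C_0$ is large. The process $h_k/\prod_{i<k}(1+\theta_i)$, stopped at $\tau\wedge\zeta$, is a bounded martingale. Hence $Eh_{\tau\wedge\zeta}$ has the form of the right side of (4).

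On $\{\zeta>\tau\}$ we have $h_\tau=\phi_m(y-S_\tau)(1+O(\lambda/m))$. The event $\{\zeta\le\tau\}$ contributes at most $Ce^{-\lambda}\phi_{2m}(y)$ to either expectation, and $e^{-\lambda}\le1/m$. This proves (4). ∎

Enlarge $C_0$ so that the parameter $C\lambda^{3/2}m^{-1/2}$ in Lemma 2 is at most $1/6$.

### The induction

Call $(R_j)_{0\le j\le m}$ an **admissible path** if $R_j=S_{\tau_j}$, where $S$ is as in Theorem 3 and $0=\tau_0\le\dots\le\tau_m$ are finite stopping times with
$$|V_{\tau_j}-V_{\tau_i}-(j-i)|\le1\qquad\text{for all } i\le j.$$
Conditionally on $\mathcal F_{\tau_i}$, the path $(R_{i+j}-R_i)_j$ is again admissible.

Fix an integer $L\ge1$ and $\lambda\ge L$. For large constants $K,K'$, set
$$\delta_l=K(\lambda^2+l\lambda^{3/2}),\qquad\delta=2K\lambda^{5/2},\qquad\Delta_l=K'\delta(\lambda+l\sqrt\lambda),\qquad\alpha_l=8^{l+1}e^{-\lambda}.$$
Note that $\delta_l\le\delta$ for $l\le L$.

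**Claim.** For $l\le L$, every admissible path of length $2^l$ can be coupled with a standard Gaussian random walk $G$ so that, outside probability $\alpha_l$,
$$|R_{2^l}-G_{2^l}|\le\delta_l,\qquad\max_j|R_j-G_j|\le\Delta_l .$$

*Proof.* If $2^l\le2C_0\lambda^3$, then (2) shows that any coupling has error at most $C\lambda^2$ outside probability $2e^{-\lambda}$. It remains to pass from length $m=2^l>C_0\lambda^3$ to length $2m$.

Couple the first half of $R$ with a Gaussian walk $G^1$. Conditionally on $\mathcal F_{\tau_m}$, couple $R^2_j=R_{m+j}-R_m$ with a Gaussian walk $G^2$. The conditional law of $G^2$ is fixed, so $G^2$ is independent of $(R_0,\dots,R_m,G^1)$. Put $e=R_m-G^1_m$, and define
$$Y_j=G^1_j,\qquad Y_{m+j}=G^1_m+G^2_j+\frac jm\,e\qquad(0\le j\le m).$$
Then $R_{m+j}-Y_{m+j}=R^2_j-G^2_j+(1-j/m)e$. So, outside probability $2\alpha_l$,
$$
|R_{2m}-Y_{2m}|\le\delta_l,\qquad\max_j|R_j-Y_j|\le\Delta_l+\delta. \tag{5}
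$$
Moreover $Y_{2m}=R_m+G^2_m$. By Lemma 2, $U=Y_{2m}/\sqrt{2m}$ is $(\varepsilon',2e^{-\lambda})$-Gaussian, with $\varepsilon'=C\lambda^{3/2}m^{-1/2}$.

*Case 1: $m\le C_1\delta^2\lambda$,* where $C_1$ is fixed in Case 2. Apply Lemma 1(a) to $U$, and complete the resulting endpoint to a Gaussian walk $G$. The endpoint error is at most $\delta_l+C\lambda^{3/2}\le\delta_{l+1}$. By (2), the uniform error is at most $C\sqrt{m\lambda}\le C\delta\lambda\le\Delta_{l+1}$. These bounds fail with probability at most $2\alpha_l+4e^{-\lambda}\le\alpha_{l+1}$.

*Case 2: $m>C_1\delta^2\lambda$.* Replacing $e$ by $\bar e=e\mathbf 1\{|e|\le\delta\}$ changes $Y$ with probability at most $\alpha_l$. After this replacement, the increments of $Y$ have the following density with respect to $\gamma$ on $\mathbb R^{2md}$:
$$f(x)=E\Big[\exp\Big(\frac{\bar e\cdot s}{m}-\frac{|\bar e|^2}{2m}\Big)\,\Big|\,G^1_j-G^1_{j-1}=x_j\text{ for }j\le m\Big],\qquad s=\sum_{j>m}x_j .$$
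For suitable $C$, the set $\{|s|>C\sqrt{m\lambda}\}$ has mass at most $e^{-\lambda}$ under both laws. Off this set, $|f-1|\le C\delta\sqrt{\lambda/m}$. By (3), the increment vector of the original $Y$ is $(\varepsilon,\alpha_l+2e^{-\lambda})$-Gaussian, with $\varepsilon=C\delta\sqrt{\lambda/m}$. We fix $C_1$ so that $\varepsilon\le1/6$.

Choose orthonormal coordinates on $\mathbb R^{2md}$ whose first $d$ components form $U$, and apply Lemma 1(b). A change of Euclidean length $t$ in the increments changes every partial sum by at most $t\sqrt{2m}$. We therefore obtain a standard Gaussian walk $G$ such that, outside probability $3\alpha_l+6e^{-\lambda}$,
$$|Y_{2m}-G_{2m}|\le C\lambda^{3/2},\qquad\max_j|Y_j-G_j|\le C\delta\sqrt\lambda .$$
None of the constants $C$ depends on $K$ or $K'$. Combining these bounds with (5) proves the claim, since $5\alpha_l+6e^{-\lambda}\le\alpha_{l+1}$. ∎

### Conclusion

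Take $\tau_0=0$ and $\tau_j=\max\{k:V_k\le j\}$ for $j\ge1$. These are stopping times because $V$ is predictable. Since $v_k\le1$, we have $j-1<V_{\tau_j}\le j$, so $R_j=S_{\tau_j}$ is admissible.

Apply the claim with $l=L$, and fill in $G$ by Brownian bridges to obtain $W$. By (2), outside probability $3e^{-\lambda}$ for each $j$,
$$|S_k-R_j|+|W(V_k)-W(j)|\le C\lambda\qquad(\tau_j\le k\le\tau_{j+1}).$$
So outside probability $C8^Le^{-\lambda}$, the uniform error is at most $\Delta_L+C\lambda\le C\lambda^4$, and the endpoint error is at most $C\lambda^{5/2}$. For (a), take $T\le2^L<2T$ and replace $\lambda$ by a large constant multiple of itself.

For (b), apply this construction successively to the blocks $2^L\le j\le2^{L+1}$, conditionally on the past and with $\lambda=3L$. The Brownian pieces are independent, and the failure probabilities are summable. On block $L$, the error is almost surely
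$$O\Big(L^4+\sum_{i<L}i^{5/2}\Big)=O(L^4).\qquad∎$$

## 3. Proof of Theorem 2(a)

Skorokhod embedding loses $n^{1/4}$ because its clock wanders by $\sqrt n$. We stabilize the clock by changing the volatility by a factor $1\pm\varepsilon$. This creates a spatial error, which we stabilize by a small drift. Girsanov's theorem then removes the drift at a small cost in total variation.

Put $\varepsilon=Kr^{2-q}$, where $K$ is a large constant. The assertion is trivial for bounded $r$, so we may assume $\varepsilon\le1/2$.

**Lemma 3 (the clock).** Let $\xi_k\ge0$ be adapted to $(\mathcal G_k)$, and put $t_k=\xi_1+\dots+\xi_k$. Let $s_k=1$ if $t_{k-1}>k-1$, and $s_k=-1$ otherwise. Suppose that
$$E[\xi_k^{p/2}\mid\mathcal G_{k-1}]\le C_*,\qquad s_kE[\xi_k-1\mid\mathcal G_{k-1}]\le-\varepsilon .$$
If $K$ is large in terms of $C_*$, then
$$\Pr\Big(\max_{k\le n}|t_k-k|>4r^2\log n\Big)\le C_*nr^{-p}+n^{-1}.$$

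*Proof.* Outside probability $C_*nr^{-p}$, we have $\xi_k\le r^2$ for all $k\le n$. Put $z_k=s_k((\xi_k\wedge r^2)-1)/r^2$, so that $|z_k|\le1$. The moment bound gives
$$E[(\xi_k-r^2)^+\mid\mathcal G_{k-1}]\le Cr^{2-q},\qquad E[z_k^2\mid\mathcal G_{k-1}]\le Cr^{-q}.$$
Since $e^z\le1+z+z^2$ for $|z|\le1$, it follows that
$$E[e^{z_k}\mid\mathcal G_{k-1}]\le1-\varepsilon r^{-2}+Cr^{-q}\le1 .$$
Hence, outside probability $1/n$, we have $\sum_{i<k\le j}z_k\le3\log n$ for all $0\le i<j\le n$.

Suppose both good events occur, and fix $j$. Let $i\le j$ be minimal such that $t_i-i,\dots,t_j-j$ are all positive or all nonpositive. Then $|t_i-i|\le r^2$, and
$$|t_j-j|=|t_i-i|+r^2\sum_{i<k\le j}z_k\le4r^2\log n.\qquad∎$$

Put $T=5n$, so that $n+4r^2\log n\le T$. Put $\theta=\varepsilon^2/r^2$.

**Lemma 4 (the drift).** Let $M$ be a continuous martingale with $M_0=0$ and $d\langle M\rangle=a_t\,dt$, where $C^{-1}\le a_t\le C$. Let $c$ be predictable with $|c-1|\le\varepsilon$. Define $Y=M+D$, where $D_0=0$ and
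$$dD=(c-1)\,dM-\theta D\,\mathbf 1\{t\le\zeta\}\,dt,\qquad\zeta=T\wedge\inf\{t:|D_t|\ge C_2r\sqrt{\log n}\}.$$
If $C_2$ is large, then $\Pr(\zeta<T)\le1/n$. Moreover, there is a probability $\widetilde\Pr$, equivalent to $\Pr$, under which $Y$ is a martingale with $d\langle Y\rangle=c^2a\,dt$, and
$$d_{\rm TV}(\Pr,\widetilde\Pr)\le C\sqrt n\,r^{3-2q}.$$

*Proof.* Up to time $\zeta$, the process $D$ agrees with
$$D^0_t=\int_0^te^{-\theta(t-s)}(c_s-1)\,dM_s .$$
For each integer $j$, the process $e^{-\theta(j-t)}D^0_t$, $t\le j$, is a martingale with quadratic variation at most $C\varepsilon^2/\theta=Cr^2$. Since $\theta\le1$, the exponential martingale inequality gives
$$\Pr\Big(\sup_{[j-1,j]}|D^0|\ge x\Big)\le2e^{-x^2/(Cr^2)}.$$
A union bound proves the first assertion. We also get $E(D^0_t)^2\le Cr^2$.

The process $\psi=\theta D\mathbf 1\{t\le\zeta\}/(ca)$ is bounded and vanishes after $T$. Let $\widetilde\Pr$ have density $\exp(\int\psi\,dM-\frac12\int\psi^2a\,dt)$. Since $dY=c\,(dM-\psi a\,dt)$, Girsanov's theorem shows that $Y$ is a $\widetilde\Pr$-martingale. The relative entropy of $\Pr$ with respect to $\widetilde\Pr$ is
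$$\tfrac12E\int\psi^2a\,dt\le Cn\theta^2r^2\le Cn\,r^{6-4q}.$$
Pinsker's inequality completes the proof. ∎

For $M$ as in Lemma 4, the exponential martingale inequality also gives, outside probability $1/n$,
$$
\max_{k\le n}\ \sup_{|t-k|\le4r^2\log n}|M_t-M_k|\le Cr\log n. \tag{6}
$$

We use the Azéma–Yor embedding [1]. For a centred law $\mu$, it is a stopping rule that depends measurably on $\mu$. Applied to a continuous martingale $M$ with $M_0=0$ and $\langle M\rangle_\infty=\infty$, it gives a finite time $\tau$ such that $M_\tau\sim\mu$ and $M_{\cdot\wedge\tau}$ is uniformly integrable. By the Doob and Burkholder–Davis–Gundy inequalities,
$$
E\langle M\rangle_\tau=\int x^2d\mu,\qquad E\langle M\rangle_\tau^{p/2}\le C\int|x|^pd\mu. \tag{7}
$$

In both constructions below, times $0=t_0\le\dots\le t_n$ are defined recursively. We write $\xi_k=t_k-t_{k-1}$, take $s_k$ as in Lemma 3, and put $u_k=1-\varepsilon s_k\in[\frac12,\frac32]$.

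### From $P$ to $Q$

Suppose $X_1,\dots,X_{k-1}$ have been constructed. Let $\mu_k\in\Theta$ be the conditional law of $X_k$ under $P$, and let $\sigma_k^2$ be its variance. From time $t_{k-1}$, run $M$ as a Brownian motion with variance rate $a=\sigma_k^2/u_k$, and set $c=\sqrt{u_k}$. Stop at the time $t_k$ that embeds $\mu_k$, and put $X_k=M_{t_k}-M_{t_{k-1}}$. After $t_n$, take $a=\overline\sigma^2$ and $c=1$.

Then $(X_1,\dots,X_n)$ has the law prescribed by $P$. By (7), $\xi_k$ has conditional mean $u_k$ and a bounded conditional moment of order $p/2$. So Lemma 3 applies.

Construct $Y$ by Lemma 4. Since $c^2a\in[\underline\sigma^2,\overline\sigma^2]$, the law $Q$ of $Y$ under $\widetilde\Pr$ belongs to $\mathcal Q$. Under $\Pr$, outside probability $C(nr^{-p}+n^{-1})$,
$$|S_k-Y_k|\le|M_{t_k}-M_k|+|D_k|\le Cr\log n\qquad(k\le n).$$
By maximal coupling, there is $B\sim Q$ that equals $Y$ outside probability $C\sqrt n\,r^{3-2q}$.

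### From $Q$ to $P$

Let $M=B$ have law $Q$. On $(t_{k-1},t_k]$ take $c=u_k^{-1/2}$, and solve the equation in Lemma 4 to obtain $Y$. Define $t_k$ by applying the embedding rule to $Y-Y_{t_{k-1}}$. The target is a fixed law in $\Theta$ of variance $\underline\sigma^2$ if $s_k=1$, and of variance $\overline\sigma^2$ if $s_k=-1$. After $t_n$, take $c=1$.

Under $\widetilde\Pr$, the process $Y$ is a martingale. So the times $t_k$ are finite, and the increments of $S'_k=Y_{t_k}$, $k\le n$, have the law prescribed by some $P\in\mathcal P$.

During step $k$, the variance rate of $Y$ lies in $[\underline\sigma^2/u_k,\overline\sigma^2/u_k]$. By (7), the conditional $\widetilde\Pr$-mean of $\xi_k$ is therefore at most $1-\varepsilon$ if $s_k=1$, and at least $1+\varepsilon$ if $s_k=-1$. The moment condition also follows from (7). Thus Lemma 3 applies under $\widetilde\Pr$.

Transfer its conclusion to $\Pr$ using the total variation bound. Outside probability $C(nr^{-p}+\sqrt n\,r^{3-2q}+n^{-1})$, we obtain
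$$|S'_k-B_k|\le|D_{t_k}|+|M_{t_k}-M_k|\le Cr\log n\qquad(k\le n).$$
Finally, maximal coupling replaces $S'$ by a walk with exactly the law prescribed by $P$, at a further cost $C\sqrt n\,r^{3-2q}$. ∎

## 4. Proof of Theorem 2(b)

We construct a walk that uses short stretches of low variance to write its own recent increments into its path. Any nearby path carries the same messages. A nearby martingale therefore contains these increments in its own filtration, and we show that it cannot follow their skewness.

Rescale so that $\overline\sigma=1$. This changes $r$ by a constant factor, which does not affect the argument. Choose $\mu_1\in\Theta$ with variance $1$ and third moment $\kappa\ne0$. Choose $\mu_0\in\Theta$ with variance $\underline\sigma^2<1$. Put
$$\Lambda=\log n,\qquad m=\lceil r^4\Lambda^J\rceil,\qquad N=\lfloor n/m\rfloor,$$
where the constant $J\ge5$ is chosen in Step 6.

Write $x\lesssim y$ if $x\le C\Lambda^Cy$ for large $n$. Write $O^*(y)$ for a quantity whose absolute value is $\lesssim y$. Until $J$ is fixed, these constants do not depend on $J$.

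### Step 1. The walk

The alphabet is $n^{-3}\mathbb Z\cap[-\Lambda,\Lambda]$. Encode its letters by binary words of a common length $O(\Lambda)$.

To transmit a bit $b$, take $uw$ independent steps with law $\mu_b$, where $w=\lceil C_3r^2\rceil$ and $u=\lceil C_3\Lambda\rceil$. To read a bit from a path segment $x$, compare
$$\Big(\frac1{uw}\sum_{i=1}^u(x_{iw}-x_{(i-1)w})^2\Big)^{1/2}$$
with $(1+\underline\sigma)/2$.

For the walk, the variables $(S_{iw}-S_{(i-1)w})^2/w$ are independent, and they are uniformly subexponential by Hoeffding's inequality. For large $C_3$, Bernstein's inequality shows that the statistic is within $(1-\underline\sigma)/8$ of the standard deviation of $\mu_b$, outside probability $n^{-3}$. A uniform perturbation of size $r$ changes the statistic by at most $2r/\sqrt w\le(1-\underline\sigma)/8$. So, outside probability $n^{-3}$, every path within distance $r$ of the walk yields the correct bit. Transmitting a letter takes $\ell\le Cr^2\Lambda^2$ steps.

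Define $P$ on $N$ blocks of length $m$. In block $j$, the first $m-\ell$ steps are independent with law $\mu_1$. The last $\ell$ steps transmit $A_j$, the letter nearest to
$$\chi_j=(S_{jm-\ell}-S_{(j-1)m-\ell})/\sqrt m,\qquad S_{-\ell}:=0 .$$
After these blocks, use $\mu_1$. Then $P\in\mathcal P$.

Let $H_1(x)=x$, $H_2(x)=x^2-1$ and $H_3(x)=x^3-3x$. Given $A_{<j}=a_{<j}$, the variable $\sqrt m\,\chi_j$ is a sum of independent centred steps: $m-\ell$ with law $\mu_1$, and at most $\ell$ others. This description makes sense for every word $a$. By Hoeffding's inequality, passing from $\chi_j$ to $A_j$ changes the first three moments by $O(n^{-2})$. Hence the conditional means $\nu_{kj}(a_{<j})$ of $H_k(A_j)$ satisfy
$$
\nu_{1j}=O(n^{-2}),\qquad\nu_{2j}=O(\ell/m),\qquad\nu_{3j}=\kappa m^{-1/2}+O(\ell/m). \tag{8}
$$

### Step 2. Reading the martingale

Take any coupling of $P$ with some $Q\in\mathcal Q$, and put
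$$\beta=\Pr\Big(\max_{k\le n}|S_k-B_k|>r\Big)+\frac1n .$$
If $\beta>1/4$ we are done, so assume $\beta\le1/4$.

Let $M_t=B_{mt}/\sqrt m$, with natural filtration $(\mathcal F_t)$. Let $\tilde A_j$ be the letter read from $B$ in block $j$, with invalid words read as $0$. It is $\mathcal F_j$-measurable. Put
$$D_j=M_j-\sum_{i\le j}\tilde A_i,\qquad\rho=C_4r\Lambda^2/\sqrt m,\qquad\eta=\beta/\sqrt N .$$

By Hoeffding's inequality, outside probability $n^{-2}$ we have $|\chi_j|\le\Lambda$ and $|S_{jm}-S_{jm-\ell}|\le\Lambda\sqrt\ell$ for all $j\le N$. So, for large $C_4$, the event
$$\mathcal E=\{\tilde A_j=A_j\text{ and }|D_j|\le\rho\text{ for all }j\le N\}$$
has probability at least $1-\beta$. Also $\ell/m\le\rho^2\le1$ and $n^{-2}\le\eta$.

### Step 3. The letters read have nearly the right conditional moments

Let $\zeta_1$ be the first $j$ with $|D_j|>\rho$, and put
$$\mathcal A_j=\sigma\big(\tilde A_i,\mathbf 1\{\zeta_1>i\}:i\le j\big)\subset\mathcal F_j .$$
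There are deterministic functions $g_{kj}$ such that, on $\{\zeta_1\ge j\}$,
$$E[H_k(\tilde A_j)\mid\mathcal A_{j-1}]=\nu_{kj}(\tilde A_{<j})+g_{kj}(\tilde A_{<j}).$$
For a word $a$, define
$$Z_j(a)=\sum_{i\le j}\sum_{k=1}^3\operatorname{sgn}\big(g_{ki}(a_{<i})\big)\big(H_k(a_i)-\nu_{ki}(a_{<i})\big).$$
Let $\zeta_2(a)$ be the first $j$ with $|Z_j(a)|>\Lambda^4\sqrt N$.

The process $Z_j(A)$ is a martingale with increments $O(\Lambda^3)$. By Azuma's inequality, $\Pr(\zeta_2(A)\le N)\le1/n$. Hence the $(\mathcal A_j)$-stopping time $\zeta=\zeta_1\wedge\zeta_2(\tilde A)$ satisfies $\Pr(\zeta\le N)\le2\beta$.

The variables $Z_{\zeta\wedge N}(\tilde A)$ and $Z_{\zeta_2(A)\wedge N}(A)$ agree on $\mathcal E$. Both are bounded by $2\Lambda^4\sqrt N$, and the second has mean zero. Therefore
$$
E\sum_{j\le\zeta\wedge N}\sum_{k=1}^3|g_{kj}(\tilde A_{<j})|=EZ_{\zeta\wedge N}(\tilde A)\le4\beta\Lambda^4\sqrt N. \tag{9}
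$$

Write $\operatorname{av}(Y_j)=N^{-1}\sum_{j=1}^NEY_j$ and $\Delta Y_j=Y_j-Y_{j-1}$. Put
$$I_j=\mathbf 1\{\zeta>j\},\qquad K_j=I_{j-1}-I_j,\qquad h_{kj}=I_{j-1}E[H_k(\tilde A_j)\mid\mathcal A_{j-1}].$$
We have $\operatorname{av}(I_{j-1})\ge1/2$. So (8) and (9) give
$$
\operatorname{av}|h_{1j}|\lesssim\eta,\qquad\operatorname{av}|h_{2j}|\lesssim\eta+\rho^2,\qquad m^{-1/2}\lesssim|\operatorname{av}(h_{3j})|+\eta+\rho^2. \tag{10}
$$

Since $\Delta\langle M\rangle_j\le1$, we have $E[|\Delta M_j|^3;|\Delta M_j|>\Lambda]\le n^{-3}$. On $\{K_j=1\}$, we have $|D_j|\le\rho+\Lambda+|\Delta M_j|$. Also $\sum_jEK_j\le2\beta$. It follows that
$$
\operatorname{av}\big(K_j(1+|D_j|^3)\big)\lesssim\beta/N+n^{-3}\lesssim\eta. \tag{11}
$$

### Step 4. The error is nearly uncorrelated with the current letter

Put $y_j=E[I_jD_j\mid\mathcal A_j]$. Then $y_0=0$, $|y_j|\le\rho$ and $y_j=I_jy_j$. We have
$$I_jD_j-I_{j-1}D_{j-1}=I_{j-1}(\Delta M_j-\tilde A_j)-K_jD_j .$$
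Because $\mathcal A_{j-1}\subset\mathcal F_{j-1}$, the martingale property of $M$ gives
$$E[\Delta y_j\mid\mathcal A_{j-1}]=-h_{1j}-E[K_jD_j\mid\mathcal A_{j-1}].$$
By (10) and (11),
$$\operatorname{av}\big((\Delta y_j)^2\big)=\frac{Ey_N^2}{N}-2\operatorname{av}(y_{j-1}\Delta y_j)\lesssim\frac{\rho^2}N+\rho\eta .$$
Set
$$\omega=\rho^2+\eta+\rho/\sqrt N+\sqrt{\rho\eta}.$$
For $k=1,2$, the Cauchy–Schwarz inequality and (10) now yield
$$
\operatorname{av}\big(I_jD_jH_k(\tilde A_j)\big)=\operatorname{av}\big(\Delta y_j\,H_k(\tilde A_j)\big)+\operatorname{av}(y_{j-1}h_{kj})=O^*(\omega). \tag{12}
$$

### Step 5. Comparing second and third moments

Let
$$U_j=\tilde A_j+D_j=D_{j-1}+\Delta M_j .$$
We compute moments of $U_j$ from each of these two expressions.

On $\{I_j=1\}$, for $k=2,3$,
$$H_k(U_j)=H_k(\tilde A_j)+kD_jH_{k-1}(\tilde A_j)+O(\Lambda\rho^2).$$
Together with (11) and (12), this gives
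$$
\operatorname{av}\big(I_{j-1}H_k(U_j)\big)=\operatorname{av}(h_{kj})+O^*(\omega),\qquad k=2,3. \tag{13}
$$

Let $\Gamma_j=1-\Delta\langle M\rangle_j\in[0,1]$ be the variance that $M$ leaves unused in block $j$. Itô's formula gives $E[(\Delta M_j)^3\mid\mathcal F_{j-1}]=3E[\Delta M_j\,\Delta\langle M\rangle_j\mid\mathcal F_{j-1}]$. Hence
$$E[H_2(U_j)\mid\mathcal F_{j-1}]=D_{j-1}^2-E[\Gamma_j\mid\mathcal F_{j-1}],$$
$$E[H_3(U_j)\mid\mathcal F_{j-1}]=D_{j-1}^3-3E[\Gamma_j(D_{j-1}+\Delta M_j)\mid\mathcal F_{j-1}].$$
The first identity, with (10) and (13), gives $\operatorname{av}(I_{j-1}\Gamma_j)\lesssim\omega$. Since $\Gamma_j\ge0$, the second identity then gives
$$\big|\operatorname{av}\big(I_{j-1}H_3(U_j)\big)\big|\le\rho^3+3(\rho+\Lambda)\operatorname{av}(I_{j-1}\Gamma_j)+3n^{-3}\lesssim\omega .$$
By (13) and (10), we conclude that
$$
m^{-1/2}\lesssim\rho^2+\eta+\rho/\sqrt N+\sqrt{\rho\eta}. \tag{14}
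$$

### Step 6. Conclusion

We have $\rho^2\le C\Lambda^{4-J/2}m^{-1/2}$. Fix $J$ so large that this term can be absorbed into the left side of (14). With $J$ fixed,
$$r^{-2}\lesssim m^{-1/2},\qquad\eta\lesssim\frac{\beta r^2}{\sqrt n},\qquad\frac\rho{\sqrt N}\lesssim\frac r{\sqrt n},\qquad\rho\eta\lesssim\frac{\beta r}{\sqrt n}.$$
Thus
$$1\lesssim\frac{\beta r^4}{\sqrt n}+\frac{r^3}{\sqrt n}+\Big(\frac{\beta r^5}{\sqrt n}\Big)^{1/2}.$$
If $r\le n^{1/6}\Lambda^{-C}$ with $C$ large, the middle term can also be absorbed. Hence $\sqrt n/r^5\lesssim\beta$. Since $\sqrt n/r^5\ge n^{-1/3}$, the term $1/n$ in the definition of $\beta$ is negligible. ∎

**Remark.** This lower bound holds on every sub-linear expectation space that carries the sequence $(X_k)$ and a $G$-Brownian motion.

Indeed, the Hahn–Banach theorem extends $E_P$ to a linear functional on the bounded Lipschitz functions of $(X_k,B_k)_{k\le n}$ that is dominated by $\hat{\mathbb E}$. By tightness, this functional is a probability measure. Its second marginal comes from some $Q\in\mathcal Q$, because $\mathcal Q$ is convex and compact. So the upper capacity of $\{\max_{k\le n}|S_k-B_k|>r/2\}$ is at least the bound in Theorem 2(b).

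## 5. Proofs of Theorem 1 and the Corollary

The classes $\mathcal P$ and $\mathcal Q$ are stable under conditioning on the past, mixing and concatenation. We may therefore couple the blocks $(2^i,2^{i+1}]$ successively, each conditionally on the joint past. The prescribed marginal is preserved, and the other marginal stays in its class. In the proof of Theorem 1, $n=2^i$ denotes the block length.

**Theorem 1(a).** Let $a=\max(1/p,1/10)$, and apply Theorem 2(a) with $r=n^a\log n$. Then $nr^{-p}\le\log^{-p}n$. If $p\ge4$, then $\sqrt n\,r^{3-2q}\le\log^{-5}n$. If $p<4$, this term is polynomially small, because $a(2q-3)=2-3/p>1/2$.

The failure probabilities are therefore summable in $i$. By the Borel–Cantelli lemma, the error on block $i$ is almost surely $O(2^{ia}i^2)$. Summing over the blocks proves (a).

**Theorem 1(b).** Normalize so that $\underline\sigma=\overline\sigma=1$. Then $\mathcal Q$ consists of Wiener measure alone. The bounded case is Theorem 3(b), after scaling.

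In general, put $b=n^{1/p}\log n$. Within the block, let $\bar S$ be the martingale whose increments are the variables $X_k\mathbf 1\{|X_k|\le b\}$, conditionally centred. Its predictable variation satisfies
$$0\le k-V_k\le Cnb^{2-p}\le Cb^2\qquad(k\le n).$$
Outside probability $C\log^{-p}n$, we have $\max_{k\le n}|S_k-\bar S_k|\le Cnb^{1-p}\le Cb$.

Extend $\bar S$ beyond time $n$ by independent signs, and apply Theorem 3(a) to $\bar S/(2b)$ with $T=n$ and $\lambda=\log n$. After rescaling $W$, we have outside probability $2/n$
$$\max_{k\le n}|\bar S_k-W(V_k)|\le Cb\log^4n,\qquad\max_{k\le n}|W(V_k)-W(k)|\le Cb\sqrt{\log n}.$$
The second bound is the Brownian modulus of continuity. Conclude as in (a).

**Theorem 1(c).** Let $r_n=n^{1/10}\log^{-C}n$, with $C$ from Theorem 2(b). That theorem gives a law $P_n$ for which the error exceeds $r_n$ with probability at least $1/5$ in every coupling. Concatenate the laws $P_{2^i}$ independently on the dyadic blocks, obtaining $P\in\mathcal P$.

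Suppose some coupling of $P$ had $S_n-B_n=O(r_n/\log n)$ a.s. Then the probability that the increment processes on block $i$ differ by more than $r_{2^i}$ would tend to zero. But the increment process of $B$ has a law in $\mathcal Q$, so this probability is at least $1/5$. This is a contradiction. ∎

**The Corollary.** Apply Theorem 2(a) with $r=n^{\max\{3/(2p+2),\,1/6\}}$. Then $n^{3/2}\le r^{p+1}$ and $n\le r^{2q-2}$, so the failure probability is at most $Cr/\sqrt n$. This gives the upper bound on $\Pi_n$. The bound on $e_n$ follows, because the expected maximal oscillation of $B$ over the unit intervals of $[0,n]$ is $O(\sqrt{\log n})$.

Now assume (S), and take $r=n^{1/6}\log^{-C}n$. Theorem 2(b) gives $\beta_n(r)>r/\sqrt n$, so $\Pi_n\ge r/\sqrt n$.

Finally, put $x=r_n/\sqrt n$, and give $\mathbb R^n$ the metric $\min(\|y-z\|_\infty,x)$. Consider the law of $(S_k/\sqrt n)_{k\le n}$ under $P_n$, and the law of $(B_{k/n})_{k\le n}$ under any $Q\in\mathcal Q$. Since $\mathcal Q$ is invariant under Brownian scaling, their Wasserstein distance is at least $x/5$.

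The set $\mathcal Q$ is convex and compact. So Kantorovich duality and the minimax theorem give a single 1-Lipschitz $F$, with values in $[0,x]$, such that
$$E_{P_n}F-\sup_{Q\in\mathcal Q}E_QF\ge x/6 .$$
Hence $e_n\ge x/6$, which is the stated bound. ∎

## 6. What remains open

The powers of the logarithm are not claimed to be optimal. In particular, I do not know whether $\log^4$ in Theorem 3 can be replaced by $\log$. The lower bound uses skewness, so the optimal rate for symmetric steps with $\underline\sigma<\overline\sigma$ is not determined here. Under (S), the exponent of $e_n$ is located only between $1/3$ and $2/5$. The case $\underline\sigma=0$ and the borderline moment conditions of [21] are not treated.
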